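\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\mathcal D_n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\piv}{\mathrm{piv}}
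\newcommand{\osc}{\mathrm{osc}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\convp}{\stackrel{\PP}{\longrightarrow}}
\newcommand{\defend}{\hfill$\spadesuit$}

\title{Cut-off with a staircase profile for\\ fast random walks on dynamical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the quenched mixing time, from the worst starting point, of a random walk on supercritical dynamical percolation on the torus $\Z_n^d$, $d\geq2$. The result holds for every density $p\in(p_c,1)$ and every refresh rate $\mu=\mu_n\to0$. To first order, the mixing time is $\log n/(2p\mu)$ plus the mixing time of a Brownian motion whose diffusivity is the conductivity of static percolation. Hence there is cut-off if and only if $\mu n^2=o(\log n)$. We also identify the mixing profile. For $\mu n^2\gg\log\log n$ it is Brownian. For $\mu n^2\ll\log\log n$, which includes the infinitely fast walk, it is a staircase that depends on neither $d$ nor $p$: the total variation distance takes the values $1,\frac12,\frac14,\dots$ and jumps from one to the next at equally spaced times.
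\end{abstract}

{\small\tableofcontents}

\section{Introduction and main results}

\subsection{Target}

A random walk that is much faster than the disconnected graph it lives on fills its component and then has to wait for the graph to change. Avena, van der Hofstad, den Hollander and Nagy \cite{AHHN} showed that this can produce a \emph{discontinuous} mixing profile. Their walk has infinite speed and moves on the cycles of a permutation built from random transpositions. Its total variation distance stays at $1$ until the walk meets the giant component, makes one jump, and afterwards follows a deterministic curve. That model has no spatial structure, and its giant never gives up a vertex.

We identify the mixing profile in a model that has neither simplification, namely \emph{supercritical dynamical percolation} on the torus. The walk has finite speed, the environment is revealed, and the starting point is then chosen in the worst possible way. The mixing time turns out to be a sum of two explicit terms. One is the time at which the last vertex stops being isolated. The other is the mixing time of a Brownian motion. When the walk is fast enough the first term dominates, and the profile is a \emph{staircase with infinitely many jumps}, each of which halves the distance to equilibrium.

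Section~\ref{s:back} reviews the literature, Sections~\ref{s:set}--\ref{s:prelim} introduce the model and the static input, Section~\ref{s:main} states the theorems, and Section~\ref{s:disc} comments on them.

\subsection{Background and earlier work}\label{s:back}

Mixing profiles on dynamic random graphs are best understood for \emph{mean-field} models. For non-backtracking walks on configuration models with rewiring, the profile may show a two-sided cut-off, a one-sided cut-off or no cut-off \cite{AGHH,AGHHN}. Cut-off on slowly evolving Erd\H os--R\'enyi graphs was proved in \cite{ST}. Dynamic permutations were treated in \cite{AHHN}, where walks of finite speed are discussed as an open problem.

Random walk on \emph{dynamical percolation} was introduced by Peres, Stauffer and Steif \cite{PSS15}. For $p<p_c$ they found the order $n^2/\mu$ of the annealed mixing time on $\Z_n^d$. For $p>p_c$, a fixed starting point and an averaged environment, they proved a lower bound of order $n^2+1/\mu$ and predicted that it is sharp. The closest predecessor of the present paper is that of Peres, Sousi and Steif \cite{PSS20}, who introduced the worst-case quenched mixing time in the supercritical phase. They bounded it by a power of $\log n$ times $n^2+1/\mu$, under the assumption that the percolation probability satisfies $\theta(p)>\frac12$. For general $p>p_c$ they obtained such a bound for mixing at a stopping time. Hermon and Sousi \cite{HS} compared the model with simple random walk on general graphs, and Gu, Jiang, Peres, Shi, Wu and Yang \cite{GJ} showed that the supercritical diffusion constant is bounded below uniformly in $\mu$. Random cluster dynamics were considered in \cite{LS,GGM}. The results on the torus in these papers concern orders of magnitude, and do not address cut-off or the profile.

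Several of our tools are classical. We bound Dirichlet eigenvalues by a logarithmic Sobolev inequality, as in \cite{GMT}, and use a level-set version of the method of Nash \cite{Nash}. The variational formula for the diffusivity goes back to \cite{KV,DFGW}. The static input comes from \cite{Bar,CCN,GM}. Counting the times at which the walk lies in the giant is also the starting point of \cite{PSS20,GJ}, where it is combined with evolving sets.

\subsection{Setting, definitions and notation}\label{s:set}

Fix $d\geq2$ and $p\in(p_c(\Z^d),1)$, and let $\mu=\mu_n\to0$. Write $\T=\Z_n^d$ and $N=n^d$, and let $\pi$ be the uniform law on $\T$. Distances $|x-y|$, diameters and balls $B(x,r)$ refer to the supremum metric. Constants $c,C$ may depend on $d$, $p$ and on parameters declared to be fixed, but not on $n$ or $\mu$. We take $n$ large throughout, and abbreviate ``with probability tending to $1$'' to whp.

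\begin{definition}[Dynamical percolation]
Every edge of $\T$ is refreshed at rate $\mu$, and is then declared open with probability $p$ and closed otherwise, independently of everything else. The configuration at time $t$ is $\eta_t$. Under $\PP$, the configuration $\eta_0$ has the stationary product law $\nu$. We write $\PP_{\eta_0}$ when $\eta_0$ is prescribed.\defend
\end{definition}

\begin{definition}[The walk and its quenched law]
Given $\eta=(\eta_t)_{t\geq0}$, the walk $X$ crosses each adjacent open edge at rate $1/(2d)$. A \emph{mass} is a function $m\geq0$ on $\T$ with total $|m|\leq1$. We write $P^\eta_m$ for the (sub-probability) law of the walk started from $m$. If the walk has law $m$ at time $t$, then its law at time $t'$ is denoted by $Q_{t,t'}m$.\defend
\end{definition}

\begin{definition}[Mixing profile and mixing time]
Put
\[
\D(t)=\max_{x\in\T}d_{\rm TV}(Q_{0,t}\one_x,\pi),\qquad \tmix(\eps)=\inf\{t\colon \D(t)\leq\eps\},
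\]
with $\D(t)=1$ for $t<0$. Both quantities are functions of the environment.\defend
\end{definition}

The jump rates are symmetric, so $Q_{t,t'}$ is doubly stochastic. Hence it does not increase the maximum of a function, and $\D$ is non-increasing. Let
\[
\cE_\eta(g,h)=\frac1{2d}\sum_{\{x,y\}\text{ open}}(g(x)-g(y))(h(x)-h(y)),\qquad \cE_\eta(g)=\cE_\eta(g,g).
\]
For $g_t=Q_{0,t}g$ and a differentiable function $\Phi$,
\begin{equation}\label{e:diss}
\frac{\dd}{\dd t}\sum_x\Phi(g_t(x))=-\cE_{\eta_t}\big(g_t,\Phi'(g_t)\big).
\end{equation}

\begin{definition}[Spread masses]
A mass $m$ is \emph{$(H,\eps)$-spread} if it is a sum of masses $m'+m''$ with $m'\leq H/N$ everywhere and $|m''|\leq\eps$. This property is preserved by $Q_{t,t'}$.\defend
\end{definition}

For a function $f$ of the configuration, let $\cV(f)=\sum_e\nu(\Var_ef)$, where $\Var_e$ is the variance over the state of $e$. The Poincar\'e and logarithmic Sobolev inequalities for product measures \cite{DSC} read
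\begin{equation}\label{e:lsi}
\Var_\nu(f)\leq\cV(f),\qquad \mathrm{Ent}_\nu(f^2)\leq C\,\cV(f).
\end{equation}
If $k$ walks move independently in the same environment, then their positions $\xi\in\T^k$ and the environment form a Markov process that is reversible for counting measure times $\nu$. Its Dirichlet form is at least
\begin{equation}\label{e:joint}
\mu\sum_{\xi}\cV\big(f(\xi,\cdot)\big).
\end{equation}
Finally, set
\[
\lambda=2dp,\qquad t_n(s)=\frac{\log N+s\log\log N}{\lambda\mu},\qquad w_n=n^2+\frac{\log\log n}{\mu}.
\]
An isolated vertex acquires an open edge at rate $\lambda\mu$, and $t_n(0)=\log n/(2p\mu)$.

\subsection{Preliminaries for supercritical percolation}\label{s:prelim}

The two lemmas below are proved in Appendix~\ref{a:static}. Let $\ell=\lceil(\log n)^b\rceil$, where $b=b(d,p)\geq2$ is a large constant.

\begin{lemma}[Finite clusters are small]\label{l:finite}
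Fix $p'>p_c$. Under every product measure on the edges of $\Z^d$ with all parameters at least $p'$, the probability that the cluster of a given vertex is finite and has diameter at least $L$ is at most $C\ee^{-cL}$.
\end{lemma}

\begin{definition}[The giant and regular configurations]
Let $G^L$ be the union of the open clusters of diameter at least $L$. We call $G=G^\ell$ the \emph{giant}, and write $G^L_t$, $G_t$ for these sets at time $t$. For $y\in G$, let $\piv(y)$ be the number of edges whose closure would remove $y$ from $G$, and put $\piv(y)=0$ for $y\notin G$. A configuration $\eta$ is \emph{regular} if, for all $z\in\T$, $r\in[\ell^4,n]$ and $g\colon\T\to\R$,
\begin{align}
|G\cap B(z,r)|&\geq c_1r^d,\label{R1}\\
\sum_{y\in B(z,\ell^4)}\piv(y)&\leq C_1\ell^{4d},\label{R2}\\
\sum_{x,y\in G\colon|x-y|\leq r}(g(x)-g(y))^2&\leq C_1r^{d+2}\,\cE_\eta(g).\label{R3}
\end{align}
\defend
\end{definition}

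The event $\{y\in G^L\}$ is increasing and depends only on the edges in $B(y,L)$. For $L\leq\ell$ its probability is at least $\theta=\theta(p)>0$.

\begin{lemma}[Regularity at all times]\label{l:reg}
The constants $b,c_1,C_1$ can be chosen such that whp $\eta_t$ is regular for all $t\leq n^3/\mu$.
\end{lemma}

\begin{definition}[Conductivity and Brownian profile]
Let $\omega$ be percolation with parameter $p$ on $\Z^d$, let $\vartheta_x$ be the shift by $x$, and let $\zeta\in\R^d$ be a unit vector. The \emph{effective conductivity} is
\begin{equation}\label{e:a}
a=\inf_\phi\frac1{2d}\sum_{i=1}^d\EE\Big[\omega(0,e_i)\big(\zeta_i+\phi(\vartheta_{e_i}\omega)-\phi(\omega)\big)^2\Big],
\end{equation}
where $\phi$ ranges over functions of finitely many edges. By symmetry $a$ does not depend on $\zeta$, and it is known that $a>0$ \cite{GM,BB}. For $u>0$, let $\Psi(u)$ be the total variation distance from Lebesgue measure of the diffusion with generator $a\Delta$ on $\R^d/\Z^d$, started from a point and run for time $u$. Put $\Psi(u)=1$ for $u\leq0$. Then $\Psi$ is continuous, and decreases strictly from $1$ to $0$ on $[0,\infty)$.\defend
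\end{definition}

\subsection{Main results}\label{s:main}

\begin{theorem}[Mixing time and cut-off]\label{t:time}
For every $\eps\in(0,1)$,
\[
\tmix(\eps)=(1+o_\PP(1))\Big[\frac{\log n}{2p\mu}+\Psi^{-1}(\eps)\,n^2\Big].
\]
In particular, $\tmix(\eps)/\tmix(\eps')\convp1$ for all $\eps,\eps'\in(0,1)$ if and only if $\mu n^2=o(\log n)$.
\end{theorem}

\begin{theorem}[Mixing profile]\label{t:profile}\mbox{}
\begin{enumerate}
\item[\rm(1)] If $\mu n^2/\log\log n\to0$, then for every $s\in\R\setminus\{0,1,2,\dots\}$,
\[
\D\big(t_n(s)\big)\convp\begin{cases}1,&s<0,\\ 2^{-\lceil s\rceil},&s>0.\end{cases}
\]
\item[\rm(2)] If $\mu n^2/\log\log n\to\infty$, then for every $u\in\R$,
\[
\D\big(t_n(0)+un^2\big)\convp\Psi(u).
\]
\end{enumerate}
\end{theorem}

As in \cite{AHHN}, the \emph{infinite-speed} walk is the evolution in which the mass is at all times averaged over each open cluster. For fixed $n$, and with time measured in units of $1/\mu$, it is the limit of our walk as $\mu\downarrow0$. Since $\mu_n$ may decay arbitrarily fast in Theorem~\ref{t:profile}(1), a diagonal argument gives the following.

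\begin{corollary}[Infinite speed]
The limit in Theorem~\ref{t:profile}{\rm(1)} also holds for the infinite-speed walk.
\end{corollary}

\subsection{Discussion}\label{s:disc}

\noindent\textbf{1.} The staircase comes from the following count. Put $T=\mu t$. A given vertex stays isolated up to time $t$ with probability of order $\ee^{-\lambda T}$. It may instead be joined briefly, on $j$ occasions, to a neighbour that is otherwise isolated. On each occasion it loses half of its mass, but the freedom to choose the occasions multiplies the probability by $T^j$. So some vertex keeps mass $2^{-j}$ as long as $NT^j\ee^{-\lambda T}\gg1$, which is until time $t_n(j)$. In \cite{AHHN} the components of the underlying graph only grow, so this mechanism is absent.

\medskip\noindent\textbf{2.} The main difficulty is to rule out all other traps. The constant $1/(2p)$ does not involve $\theta(p)$, even though for $p$ close to $p_c$ a single walk can avoid the giant much more cheaply than by staying isolated. The reason is that the quenched law is trapped only if \emph{many} independent walks in the same environment are trapped. To locate the steps, this has to be proved with an error $(\log n)^{o(1)}$, for events of probability about $1/N$.

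\medskip\noindent\textbf{3.} The factor $\log n$ is the price for choosing the starting point after seeing the environment. It does not conflict with the prediction of \cite{PSS15}, which concerns a fixed starting point.

\medskip\noindent\textbf{4.} We start the environment in equilibrium. Some assumption of this kind is needed: if all edges are open initially and $\mu\leq n^{-d-3}$, then the walk mixes before the first refresh. From any $\eta_0$, however, whp all edges have been refreshed by time $(d+1)\mu^{-1}\log n$. Theorem~\ref{t:time} therefore gives $\tmix(\eps)\leq C_\eps(n^2+\mu^{-1}\log n)$ whp, uniformly in $\eta_0$. For fixed $\eps$ this sharpens the bound of \cite{PSS20} and removes the condition $\theta(p)>\frac12$.

\medskip\noindent\textbf{5.} We do not identify the profile in the crossover regime $\mu n^2\asymp\log\log n$. There the proof only shows that the window has order at most $\mu^{-1}\log\log n$. Nor do we describe the individual steps on the finer scale $1/\mu$.

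\paragraph{Organisation of the paper.}
Section~\ref{s:traps} finds the time needed to dilute the mass at a single vertex. Section~\ref{s:spread} shows that diluted mass quickly acquires a bounded density. Section~\ref{s:mix} follows bounded densities to equilibrium and proves the theorems. Appendix~\ref{a:static} contains the static estimates, and Appendix~\ref{a:hom} identifies the diffusivity.

\section{Escape from isolated vertices}\label{s:traps}

We first construct the traps behind the staircase (Section~\ref{s:low}), and then show that no vertex can hold on to its mass for longer (Section~\ref{s:up}). The giant plays no role here.

\subsection{Long-lived traps}\label{s:low}

\begin{lemma}[Lower bound on the profile]\label{l:low}
Fix an integer $j\geq0$ and $s<j$. Then whp $\D(t_n(s))\geq2^{-j}-1/N$.
\end{lemma}

\begin{proof}
Measure time in units of $1/\mu$, and put $T=\mu t_n(s)$. Take an edge $e=\{v,v'\}$ and a set $I$ of $j$ even integers in $[2,T-1]$. Let $E_I$ be the event that:
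\begin{itemize}
\item all edges at $v$ are closed at time $0$;
\item for each $i\in I$, the edge $e$ is refreshed exactly twice in $[i,i+1]$, first to open and then to closed, and apart from this no edge at $v$ is refreshed to open in $[0,T]$;
\item for each $i\in I$, every other edge at $v'$ is refreshed in $[i-1,i]$, and all its refreshes in $[i-1,i+1]$ are to closed.
\end{itemize}
On $E_I$ the vertex $v$ is isolated, except during $j$ periods in which $\{v,v'\}$ is a cluster. In each such period $v$ keeps at least half of its mass. So the walk started at $v$ is at $v$ at time $T$ with probability at least $2^{-j}$.

The events $E_I$ are disjoint, each has probability at least $c\ee^{-\lambda T}$, and there are at least $cT^j$ of them. We can choose $cN$ pairs $\{v,v'\}$ that involve disjoint sets of edges. Since $NT^j\ee^{-\lambda T}\asymp(\log N)^{j-s}\to\infty$, whp one of the events occurs for one of the pairs.
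\end{proof}

\subsection{Dilution of a point mass}\label{s:up}

\begin{lemma}[Time needed for $j$ halvings]\label{l:halve}
Fix $j\geq1$ and $\delta\in(0,1)$, and suppose that $\mu\leq1/n$. For every $x$ there is a stopping time $\tau_x$ of the environment such that $Q_{0,\tau_x}\one_x$ is at most $2^{-j}+3\delta$ everywhere, exceeds $\delta$ at no more than one vertex, and
\[
\PP(\mu\tau_x>T)\leq C(1+T)^{j-1}\ee^{-\lambda T},\qquad 0\leq T\leq(\log n)^2.
\]
\end{lemma}

\begin{proof}
Put $\gamma=\delta^2/8$, and fix $h\geq1$ with $\ee^{-h/d}\leq\delta$. We proceed in rounds. Let $m$ be the law of the walk at the start of a round. If $m$ has the two required properties, then we stop, and this defines $\tau_x$. Otherwise we select a set $S$ as follows.
\begin{itemize}
\item \emph{Type A: $m$ exceeds $\delta$ at exactly one vertex $v$.} Take $S=\{v\}$. Its edge boundary $\partial S$ has $2d$ elements.
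\item \emph{Type B: $m$ exceeds $\delta$ at two or more vertices.} At most $2/\delta$ values of $m$ exceed $\delta/2$, so some open subinterval of $(\delta/2,\delta)$ of length $\gamma$ contains no value of $m$. Let $S$ consist of the vertices whose mass lies above this interval. Then $2\leq|S|\leq2/\delta$. At least $2d-1$ axis-parallel lines meet $S$, and each contains two edges of $\partial S$. Hence $|\partial S|\geq4d-2$.
\end{itemize}
We wait until an edge $e\in\partial S$ is open, which may take no time, and then wait for a further time $h$. This ends the round. The round is \emph{successful} if $e$ is not refreshed during the last $h$ units of time. Before $e$ opens, no mass crosses $\partial S$. So the minimum over $S$ does not decrease, and the maximum outside $S$ does not increase.

\medskip\noindent\textbf{1. There are at most $j$ successful rounds of type A.}
Start a unit mass at $v$ when $e$ opens, and let $y(t)$ be the part of it that is at $v$ a time $t$ later. As long as $y>\frac12$, every other vertex carries at most $1-y$, and so $y'\leq-(y-\frac12)/d$. Once $y$ reaches $\frac12$, the maximum is $\frac12$ and cannot grow. Hence after time $h$ the maximum is at most $(1+\delta)/2$.

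When $e$ opens, the actual law is bounded by $M\one_v+\delta$, where $M$ is its maximum. A successful round therefore reduces $M$ to at most $M/2+3\delta/2$, that is, it at least halves $M-3\delta$. After $j$ such rounds $M\leq2^{-j}+3\delta$, and type A cannot occur again.

\medskip\noindent\textbf{2. There are at most $J=\lceil16d/\gamma^3\rceil$ successful rounds of type B.}
When $e$ opens, the masses at its endpoints differ by at least $\gamma$. Masses change at rate at most $1$, so the difference remains at least $\gamma/2$ for a time $\gamma/4$. By \eqref{e:diss}, the sum of the squared masses drops by at least $\gamma^3/(16d)$. This sum is non-increasing and starts at $1$.

\medskip\noindent\textbf{3. Duration.}
Given the past, the first waiting time of a round is dominated by an exponential variable of rate $\lambda\mu$ for type A, and of rate $(4d-2)p\mu$ for type B. Independently of this, the round is successful with probability $q=\ee^{-\mu h}=1-O(1/n)$. Read the dominating variables and the success indicators from two independent i.i.d.\ lists, one for each type. A geometric sum of exponential variables is exponential, so
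\[
\tau_x\leq\sum_{i=1}^jY_i+\sum_{i=1}^JY_i'+hR.
\]
Here the $Y_i,Y_i'$ are independent exponential variables with rates $q\lambda\mu$ and $q(4d-2)p\mu$, and $R$ is the number of rounds. We have $\PP(R>n)\leq\ee^{-n}$ and $\mu hn\leq h$. Because $4d-2>2d$, the moments $\EE[\ee^{\lambda\mu Y_i'}]$ are bounded. Finally, in the stated range of $T$,
\[
\PP\Big(\mu\sum_{i=1}^jY_i>T\Big)\leq C(1+T)^{j-1}\ee^{-q\lambda T}\leq C(1+T)^{j-1}\ee^{-\lambda T}.
\]
Conditioning on the $Y_i'$ gives the claim.
\end{proof}

\section{Spreading through the giant}\label{s:spread}

This section proves the following key estimate.

\begin{proposition}[Bounded density from every starting point]\label{p:key}
Fix $j\geq1$, $s>j-1$ and $\eps,\beta>0$. There is a constant $H$ such that whp $Q_{0,t_n(s)+\beta w_n}\one_x$ is $(H,2^{-j}+\eps)$-spread for all $x\in\T$.
\end{proposition}

Section~\ref{s:occ} shows that time spent in the giant lowers the density. Section~\ref{s:reach} shows that diluted mass reaches the giant, and Section~\ref{s:stay} that it stays there for a while. The last two estimates hold for an arbitrary initial configuration. This allows us to apply them at the time $\tau_x$, when the environment may be far from typical. The pieces are combined in Section~\ref{s:comb}.

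\subsection{Time spent in the giant}\label{s:occ}

\begin{lemma}[Stationary walks]\label{l:stat}
Start one or two walks from independent uniform points, and let $\Lambda$ be the amount of time in $[0,t]$ during which all of them are in the giant. There is a constant $c_2>0$ such that $\PP(\Lambda<c_2t)\leq\ee^{-c_2\mu t}$.
\end{lemma}

\begin{proof}
For fixed positions, the event $E$ that all of them are in the giant satisfies $\nu(E)\geq\theta^2$, by the Harris inequality. Since $\nu(E)\nu(f)^2\leq2\nu(f^2\one_E)+2\Var_\nu(f)$, it follows from \eqref{e:lsi} that
\[
\cV(f)+\nu(f^2\one_E)\geq2c_2\,\nu(f^2),\qquad 2c_2=(1+2\theta^{-2})^{-1}.
\]
By \eqref{e:joint} and the Feynman--Kac formula, $\EE[\ee^{-\mu\Lambda}]\leq\ee^{-2c_2\mu t}$. Now apply Markov's inequality.
\end{proof}

\begin{lemma}[Time in the giant lowers the density]\label{l:nash}
Fix $\eps>0$. Suppose that the environment is regular during $[0,t]$, and let $\ell^{10}\leq\tau\leq t$. Let $\Lambda$ be the amount of time in $[0,t]$ that the walk spends in the giant. Then, for every mass $m$,
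\[
Q_{0,t}m\ \text{ is }\ \Big(C\,\frac t\tau\Big(1+\frac{n^2}\tau\Big)^{d/2},\ P_m^\eta(\Lambda<\tau)+\eps\Big)\text{-spread}.
\]
\end{lemma}

\begin{proof}
Put $m_\sigma=Q_{0,\sigma}m$, and let $h\geq4/(c_1N)$. Define $\Phi$ by $\Phi(0)=\Phi'(0)=0$ and $\Phi''=(2/h)\one_{[h/2,h]}$, and put $g_\sigma=\Phi'(m_\sigma)$. We have $0\leq\Phi(y)\leq y$ and $\cE(m_\sigma,g_\sigma)\geq\frac h2\cE(g_\sigma)$. So \eqref{e:diss} gives
\[
\int_0^t\cE_{\eta_\sigma}(g_\sigma)\,\dd\sigma\leq2/h.
\]
The function $g_\sigma$ equals $1$ where $m_\sigma\geq h$, and it is non-zero at no more than $2/h$ vertices. Take $r=\max\{\ell^4,(4/(c_1h))^{1/d}\}\leq n$. By \eqref{R1}, every ball of radius $r$ contains at least $c_1r^d/2$ vertices of $G_\sigma$ at which $g_\sigma=0$. By \eqref{R3}, at most $Cr^2\cE_{\eta_\sigma}(g_\sigma)$ vertices of $G_\sigma$ therefore have $m_\sigma\geq h$. Consequently,
\[
\int_0^tP^\eta_m\big(X_\sigma\in G_\sigma,\ h\leq m_\sigma(X_\sigma)<2h\big)\,\dd\sigma\leq Cr^2\leq C(h^{-2/d}+\ell^8).
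\]
Let $K$ be a large constant, put $h_0=(K/\min\{\tau,n^2\})^{d/2}$, and sum over $h=2^ih_0\leq1$. The expected time during which $X_\sigma\in G_\sigma$ and $m_\sigma(X_\sigma)\geq h_0$ is then at most $C(\tau/K+\ell^9)$. This time exceeds $\tau/2$ with probability at most $C(1/K+1/\ell)$.

Now run a clock that rings at rate $K/\tau$ while $X_\sigma\in G_\sigma$ and $m_\sigma(X_\sigma)<h_0$. Let $m'$ be the law of $X_t$ on the event that the clock has rung, and let $m''=m_t-m'$. Then
\[
|m''|\leq P^\eta_m(\Lambda<\tau)+C(1/K+1/\ell)+\ee^{-K/2}.
\]
The first ring occurs at a given vertex during $\dd\sigma$ with probability at most $(K/\tau)h_0\,\dd\sigma$. Since $Q_{\sigma,t}$ does not increase maxima, $m'\leq Kh_0t/\tau$. Choosing $K$ large enough in terms of $\eps$ completes the proof.
\end{proof}

\subsection{Reaching the giant}\label{s:reach}

In the next lemma the rate $A$ can be made arbitrarily large, provided that the mass is sufficiently diluted.

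\begin{lemma}[Diluted mass reaches the giant]\label{l:reach}
Fix $A,\eps>0$. There is a $\delta>0$ with the following property. Fix $\beta_0>0$ and put $U=\beta_0\log\log n$. Then, for $n$ large, all $\eta_0$ and all masses $m\leq\delta$,
\[
\PP_{\eta_0}\Big(P_m^\eta\big(X_t\notin G_t\text{ for all }t\leq3U/\mu\big)>\eps\Big)\leq\ee^{-AU}.
\]
\end{lemma}

\begin{proof}
Measure time in units of $1/\mu$, and put $L=\lceil U^2\rceil$.

\medskip\noindent\textbf{1. Confinement.}
Let $K\in\{L,\ell\}$. If the walk is at $z\notin G^K$, then its cluster lies in $B(z,K)$, and cannot change until an edge of $B(z,K)$ is refreshed. Restart the argument at that refresh. As long as the walk avoids $G^K$, these restarts occur at rate at most $CK^d$, and the walk moves at most $K$ between two of them. Put $R_K=C_2K^{d+1}U$ with $C_2$ large. From any state, the annealed probability that the walk avoids $G^K$ for a time at most $3U$ and moves further than $R_K$ during that time is at most $\ee^{-K^dU}$, by a Poisson tail bound.

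\medskip\noindent\textbf{2. Reduction to a small box.}
If the walk avoids $G$ during $[0,3U]$, then one of the following events occurs:
\begin{itemize}
\item[(a)] it avoids $G$ and leaves $B(X_0,R_\ell)$ during $[0,3U]$;
\item[(b)] for some $t\in[U,3U]$, the ball $B(X_0,R_\ell)$ meets $G^L_t\setminus G_t$;
\item[(c)] it avoids $G^L$ and leaves $B(X_U,R_L)$ during $[U,3U]$;
\item[(d)] it avoids $G^L$ and stays in $B(X_U,R_L)$ during $[U,3U]$.
\end{itemize}
Part 1 bounds the annealed probabilities of (a) and (c). For (b), note that at time $t\geq U$ the configuration has a product law with parameters at least $p(1-\ee^{-U})$, which is bounded away from $p_c$. The same holds just after a refresh at such a time. Apply Lemma~\ref{l:finite}, with a union bound over $y\in B(X_0,R_\ell)$, over time $U$ and over the refresh times in $B(y,\ell)$. This bounds the probability of (b) by $\ell^C\ee^{-cL}\leq\ee^{-cU^2/2}$.

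By Markov's inequality, the quenched probability of (a), (b) or (c) is at most $\eps/2$, except on an event of probability $o(\ee^{-AU})$. It remains to bound the quenched probability $q$ of (d).

\medskip\noindent\textbf{3. Many vertices cannot all avoid $G^L$.}
Let $M$ be a large constant and $k=M(4M+1)^d$. Any $k$ distinct vertices include $M$ vertices at mutual distances greater than $2M$. These belong to $G^M$ independently, each with probability at least $\theta$. By Lemma~\ref{l:finite}, the $\nu$-probability that none of the $k$ vertices is in $G^L$ is therefore at most
\[
\eps_M=(1-\theta)^M+CM\ee^{-cM}.
\]
If $f$ vanishes outside this event, then $\mathrm{Ent}_\nu(f^2)\geq\nu(f^2)\log(1/\eps_M)$ by Jensen's inequality. Put $\Gamma=3A$. By \eqref{e:lsi} we can fix $M$ so large that
\begin{equation}\label{e:fk}
\cV(f)\geq\Gamma\,\nu(f^2)\qquad\text{for all such }f.
\end{equation}

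\medskip\noindent\textbf{4. Comparison with $k$ walks.}
Run $k$ walks from $m$, independently given the environment. Let $W$ be the event that all of them satisfy (d), and let $Z$ be the amount of time in $[2U,3U]$ during which two of them share a vertex. We estimate the expectation of $\one_W\ee^{-\Gamma Z}$ from both sides.

Condition on everything up to time $U$. On $W$ the positions stay in a set $\Xi\subset\T^k$ of size $U^{O(1)}$, and only a set $F$ of $U^{O(1)}$ edges matters. The law of $\eta_{2U}$ on $F$ has density at most $(1+C\ee^{-U})^{|F|}\leq2$ with respect to $\nu$. From time $2U$ on, kill the joint process when the positions leave $\Xi$ or one of them is in $G^L$, and also kill it at rate $\Gamma$ while two positions coincide. By \eqref{e:joint} and \eqref{e:fk}, the killed semigroup has $L^2$-norm at most $\ee^{-\Gamma t}$. Summing over the possible positions at time $2U$, we get
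\begin{equation}\label{e:kup}
\EE_{\eta_0}\big[\one_W\ee^{-\Gamma Z}\big]\leq U^{O(1)}\ee^{-\Gamma U}.
\end{equation}

Now fix the environment. The event $W$ has quenched probability $q^k$. Given $W$, the walks are independent, and each is at a given vertex at a given time with probability at most $\delta/q$. So the conditional mean of $Z$ is at most $Uk^2\delta/(2q)$. Take $\delta=\eps/(2k^2)$. If $q>\eps/2$, then this mean is at most $U/2$, and by Jensen's inequality the quenched expectation of $\one_W\ee^{-\Gamma Z}$ is at least $(\eps/2)^k\ee^{-\Gamma U/2}$. Comparison with \eqref{e:kup} gives
\[
\PP_{\eta_0}(q>\eps/2)\leq U^{O(1)}\ee^{-\Gamma U/2}=o(\ee^{-AU}).\qedhere
\]
\end{proof}

\subsection{Staying in the giant}\label{s:stay}

\begin{lemma}[Exit rate from the giant]\label{l:stay}
Start from any configuration $\eta_0$ and any vertex of its giant. The annealed probability that the walk leaves the giant by time $t$, with the environment regular until it leaves, is at most $C\mu(t+\ell^{d+9})$.
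\end{lemma}

\begin{proof}
The walk can leave the giant only through the closure of an edge, and this happens at rate at most $\mu\,\piv(X_\sigma)$. Let $m_\sigma$ be its quenched law. It suffices to show that
\begin{equation}\label{e:pivint}
\int_0^t\one_{\{\eta_\sigma\text{ regular}\}}\sum_ym_\sigma(y)\,\piv(y)\,\dd\sigma\leq C(t+\ell^{d+9}).
\end{equation}
Let $\eta$ be regular, let $m$ be a mass, and put $r=\ell^4$. By \eqref{R1}, for $y\in G$,
\[
m(y)\leq\frac2{c_1r^d}\sum_{z\in G\cap B(y,r)}\Big[m(z)+\big(\sqrt{m(y)}-\sqrt{m(z)}\big)^2\Big].
\]
Multiply by $\piv(y)$ and sum over $y$. Use \eqref{R2} for the first term, and $\piv\leq C\ell^d$ together with \eqref{R3} for the second. This gives
\[
\sum_ym(y)\,\piv(y)\leq C+C\ell^{d+8}\,\cE_\eta(\sqrt m).
\]
Since $\cE(m,\log m)\geq4\cE(\sqrt m)$, identity \eqref{e:diss} with $\Phi(y)=y\log y$ shows that $\int_0^t\cE_{\eta_\sigma}(\sqrt{m_\sigma})\,\dd\sigma\leq\log N$. This proves \eqref{e:pivint}.
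\end{proof}

\subsection{Proof of Proposition~\ref{p:key}}\label{s:comb}

By Lemma~\ref{l:reg} we may work on the event $\mathcal R$ that the environment is regular up to time $n^3/\mu$. We prove the claim with $8\eps$ in place of $\eps$. Put
\[
H_n=(\log n)^\alpha(1+\mu n^2)^d,\qquad\alpha=c_2\beta/2.
\]
We first show that
\begin{equation}\label{e:first}
\text{whp, }\ Q_{0,t_n(s)}\one_x\ \text{ is $(H_n,2^{-j}+6\eps)$-spread for all $x$.}
\end{equation}
This is trivial when $\mu>1/n$, because then $H_n\geq N$. So in parts 1 and 2 we assume that $\mu\leq1/n$.

\medskip\noindent\textbf{1. One block of time.}
Put $A=8\lambda$, and take $\delta\leq\eps$ from Lemma~\ref{l:reach} with $A+1$ in place of $A$. Let $U=\beta_0\log\log n$ with $\beta_0$ small, and let $\tau=\ee^{-(A+1)U}/\mu$. Consider a block of time of length $4U/\mu$ that starts from an arbitrary configuration and a mass $m\leq\delta$.

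Apply Lemma~\ref{l:reach}. Then apply Lemma~\ref{l:stay} at the first time the walk is in the giant, followed by Markov's inequality. Outside an event of probability at most
\[
\ee^{-(A+1)U}+C\eps^{-1}\mu(\tau+\ell^{d+9})\leq\ee^{-AU},
\]
either the environment fails to be regular during the block, or the quenched probability of spending less than $\tau$ in the giant is at most $2\eps$. If the environment is regular, then by Lemma~\ref{l:nash} the mass at the end of the block is $(H',3\eps)$-spread, where
\[
H'=CU\ee^{(A+1)U}\big(1+\mu n^2\ee^{(A+1)U}\big)^{d/2}.
\]
For $\beta_0$ small enough, $H'\leq H_n$.

\medskip\noindent\textbf{2. Union bound over the starting points.}
Let $\tau_x$ be as in Lemma~\ref{l:halve}, and put $T=\mu t_n(s)$. At time $\tau_x$ the law of the walk is the sum of one atom of size at most $2^{-j}+3\eps$ and a mass bounded by $\delta$. Follow the second part through consecutive blocks. It remains bounded by $\delta$, and once it is $(H_n,3\eps)$-spread it remains so. There are $\lfloor(T-\mu\tau_x)^+/4U\rfloor$ complete blocks before time $t_n(s)$. By part 1 and the strong Markov property, the probability that $\mathcal R$ holds and all of these blocks fail is at most
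\[
\ee^{AU}\,\EE\big[\ee^{-2\lambda(T-\mu\tau_x)^+}\big]\leq\ee^{AU}\sum_{i\geq0}\ee^{-2\lambda i}\,\PP(\mu\tau_x>T-i-1)\leq C\ee^{AU}T^{j-1}\ee^{-\lambda T}.
\]
Summing over $x$ gives at most $C(\log N)^{A\beta_0+j-1-s}$. This tends to $0$ if $\beta_0<(s-j+1)/A$, which proves \eqref{e:first}.

\medskip\noindent\textbf{3. From $H_n$ to a constant.}
Put $t=\beta w_n$. Let $q$ be the quenched probability that a walk started from $\pi$ at time $t_n(s)$ spends less than $c_2t$ in the giant during the next $t$ units of time. By Lemma~\ref{l:stat},
\[
H_n\,\EE[q]\leq(\log n)^{-\alpha}(1+\mu n^2)^d\,\ee^{-c_2\beta\mu n^2}\to0.
\]
So whp $H_nq\leq\eps$. For every mass bounded by $H_n/N$, the corresponding probability is then at most $\eps$. By Lemma~\ref{l:nash} with $\tau=c_2t\geq c_2\beta n^2$, all such masses are $(H,2\eps)$-spread a time $t$ later, for a constant $H$. Together with \eqref{e:first}, this completes the proof.\qed

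\section{From bounded density to equilibrium}\label{s:mix}

The law of the walk depends on the past of the environment and on an adversarial starting point. We therefore need estimates that hold for all bounded densities at once. Section~\ref{s:osc} proves a smoothing inequality of this kind, Section~\ref{s:bdd} converts it into mixing estimates, and Section~\ref{s:proofs} proves the theorems. Throughout, $\|g\|^2=N^{-1}\sum_x|g(x)|^2$.

\subsection{Smoothing}\label{s:osc}

Put $V_r=|B(0,r)|$ and
\[
\osc_r(g)=\frac1{NV_r}\sum_{|x-y|\leq r}(g(x)-g(y))^2.
\]

\begin{lemma}[Oscillation and dissipation]\label{l:osc}
Let $r\in[\ell^4,n]$ and $t,\kappa>0$. There is a function $\Theta\geq0$ of the environment on $[0,t]$ with
\[
\EE[\Theta]\leq\ee^{-c_2\kappa t/2}+\frac N{V_r}\,\ee^{-c_2\mu t}+\frac{Ct}{r^2}\,\one_{\{r<n\}},
\]
such that, if the environment is regular during $[0,t]$, then for all $g\colon\T\to[-1,1]$,
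\[
\osc_r(Q_{0,t}g)\leq C\kappa r^2\big(\|g\|^2-\|Q_{0,t}g\|^2\big)+4\Theta.
\]
\end{lemma}

\begin{proof}
Put $g_\sigma=Q_{0,\sigma}g$. Choose $(Y_t,Y'_t)$ uniformly among the pairs at distance at most $r$, and run two independent walks $Y,Y'$ from there \emph{backwards} in time. Given the environment, $g_\sigma(Y_\sigma)-g_\sigma(Y'_\sigma)$ is a martingale as $\sigma$ decreases. By double stochasticity, the law of $(Y_\sigma,Y'_\sigma)$ is at most $1/(NV_r)$ at every point.

Stop the pair at rate $\kappa$ while both walks are in $G_\sigma$ and $|Y_\sigma-Y'_\sigma|\leq3r$. Let $\Theta$ be the quenched probability that the pair reaches time $0$ without being stopped. By optional stopping and \eqref{R3},
\[
\osc_r(g_t)\leq\frac\kappa{NV_r}\int_0^t\sum_{x,y\in G_\sigma\colon|x-y|\leq3r}(g_\sigma(x)-g_\sigma(y))^2\,\dd\sigma+4\Theta\leq\frac{C\kappa r^2}N\int_0^t\cE_{\eta_\sigma}(g_\sigma)\,\dd\sigma+4\Theta.
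\]
By \eqref{e:diss}, the last integral equals $\frac N2(\|g\|^2-\|g_t\|^2)$.

It remains to bound $\EE[\Theta]$. The reversed environment has the same law as the original one, and the starting pair has density at most $N/V_r$ with respect to $\pi\otimes\pi$. By Lemma~\ref{l:stat}, the walks are jointly in the giant for less than $c_2t$ with probability at most $(N/V_r)\ee^{-c_2\mu t}$. A stationary walk has mean squared displacement at most $C\sigma$ after time $\sigma$, uniformly in $n$ and $\mu$ \cite[Theorem~1.9]{PSS15}. Hence the walks spend more than $c_2t/2$ at distance greater than $3r$ with probability at most $Ct/r^2$, and this cannot happen when $r=n$. In the remaining case the stopping rate is $\kappa$ for a time at least $c_2t/2$.
\end{proof}

\subsection{Mixing of bounded densities}\label{s:bdd}

For $q\in\Z^d$, put $\chi_q(x)=\ee^{2\pi\ii q\cdot x/n}$ and $\Lambda_q=4\pi^2a\sum_iq_i^2$. The next lemma is proved in Appendix~\ref{a:hom}.

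\begin{lemma}[Homogenisation]\label{l:hom}
Suppose that $\mu n^2\to\infty$. For fixed $q\in\Z^d$ and $u>0$,
\[
\EE\big\|Q_{0,un^2}\chi_q-\ee^{-\Lambda_qu}\chi_q\big\|^2\to0\qquad\text{and}\qquad E_{\one_0}^\eta\big[\chi_q(X_{un^2})\big]\convp\ee^{-\Lambda_qu}.
\]
\end{lemma}

For a constant $H$, define
\[
\Delta_H(t)=\sup\Big\{\tfrac12\sum_x\big|Q_{0,t}m(x)-|m|/N\big|\colon\ m\text{ a mass with }m\leq H/N\Big\}.
\]
This quantity is non-increasing in $t$.

\begin{proposition}[Uniform mixing of bounded densities]\label{p:bdd}
Fix $H$ and $\eps>0$.
\begin{enumerate}
\item[\rm(1)] For all sufficiently large constants $K$, $\ \limsup_n\PP\big(\Delta_H(K(n^2+1/\mu))>\eps\big)\leq\eps$.
\item[\rm(2)] If $\mu n^2\to\infty$ and $u>0$, then whp $\Delta_H(un^2)\leq\Psi(u)+\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
We assume that the environment is regular, and put $g=Nm/H$.

(1) Apply Lemma~\ref{l:osc} with $r=n$, $t=K(n^2+1/\mu)$ and $\kappa=\sqrt K/t$. Since $\osc_n$ is twice the variance under $\pi$, the Cauchy--Schwarz inequality gives
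\[
\Delta_H(t)^2\leq CH^2\big(K^{-1/2}+\Theta\big),\qquad\EE[\Theta]\leq\ee^{-c_2\sqrt K/2}+\ee^{-c_2K}.
\]

(2) Let $\gamma>0$ be small. Choose $K$ with $\ee^{-c_2K/2}\leq\gamma$, an integer $M\geq K/\gamma^2$, and $\rho\in(0,\frac14)$ with $M\rho^2\leq1$. Put $r=\rho n$, $t=\gamma r^2$ and $\kappa=K/t$, so that $Mt\leq\gamma n^2$. Apply Lemma~\ref{l:osc} on each of $M$ consecutive intervals of length $t$. The dissipation terms telescope, and we obtain
\[
\frac1M\sum_{i=1}^M\osc_r(Q_{0,it}g)\leq C\gamma+4\bar\Theta,\qquad\EE[\bar\Theta]\leq C\gamma+o(1),
\]
where $\bar\Theta$ does not depend on $g$. So, with probability at least $1-C\sqrt\gamma-o(1)$, for every $g$ there is an $i\leq M$ such that $g_i=Q_{0,it}g$ satisfies $\osc_r(g_i)\leq C\sqrt\gamma$.

Index the Fourier modes by $q\in(-n/2,n/2]^d$. The Fourier transform of the uniform law on $B(0,r)$ is at most $\frac12$ when $\max_l|q_l|\geq C/\rho$. Hence the projection of $g_i$ on these modes has squared norm at most $\osc_r(g_i)$. The other modes are bounded in number, and so are the possible values of $i$. Let $P_v$ be the operator that multiplies $\chi_q$ by $\ee^{-\Lambda_qv}$. Both $P_v$ and $Q$ are contractions, so Lemma~\ref{l:hom} gives, uniformly in $g$,
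\[
\|Q_{0,un^2}g-P_vg_i\|\leq C\gamma^{1/4}+o_\PP(1),\qquad v=u-it/n^2\in[u-\gamma,u].
\]
The convolution kernel of $P_v$, multiplied by $N$, is uniformly within $o(1)$ of the heat kernel on $\R^d/\Z^d$ evaluated at the points $x/n$. By convexity,
\[
\Delta_H(un^2)\leq\Psi(u-\gamma)+CH\gamma^{1/4}+o_\PP(1)
\]
on the above event. Let $\gamma\downarrow0$.
\end{proof}

\subsection{Proofs of the main theorems}\label{s:proofs}

Fix $j,s,\eps,\beta$ and $H$ as in Proposition~\ref{p:key}. That proposition shows that whp
\begin{equation}\label{e:master}
\D\big(t_n(s)+\beta w_n+t\big)\leq2^{-j}+\eps+\tilde\Delta_H(t)\qquad\text{for all }t\geq0.
\end{equation}
Here $\tilde\Delta_H$ is $\Delta_H$ for the environment shifted in time by $t_n(s)+\beta w_n$. By stationarity, it has the same law as $\Delta_H$.

\begin{proof}[Proof of Theorem~\ref{t:profile}{\rm(1)}]
The lower bounds follow from Lemma~\ref{l:low}, with $j=0$ for $s<0$ and $j=\lceil s\rceil$ for non-integer $s>0$. For the upper bound, let $s>0$ and $j=\lceil s\rceil$, and pick $s'\in(j-1,s)$. In this regime $w_n\sim\mu^{-1}\log\log n$, so $t_n(s')+2\beta w_n\leq t_n(s)$ for small $\beta$. Moreover, $\beta w_n/(n^2+1/\mu)\to\infty$. Apply \eqref{e:master} with $s'$ in place of $s$ and $t=\beta w_n$, and use Proposition~\ref{p:bdd}(1). This gives $\D(t_n(s))\leq2^{-j}+\eps+o_\PP(1)$, where $\eps$ is arbitrary.
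\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:profile}{\rm(2)}]
In this regime $w_n\sim n^2$, and $t_n(s)=t_n(0)+o(n^2)$ for fixed $s$. For $u>0$ and $\beta<u/2$, inequality \eqref{e:master} with $s=j$ and Proposition~\ref{p:bdd}(2) show that whp
\[
\D(t_n(0)+un^2)\leq2^{-j}+2\eps+\Psi(u-2\beta).
\]
Letting $j\to\infty$ and $\eps,\beta\downarrow0$ gives the upper bound. For $u\leq0$ it is trivial.

For the lower bound, fix $v>\max\{u,0\}$ and choose $cN$ pairwise non-adjacent vertices. Call such a vertex \emph{late} if it is isolated throughout $[0,t_n(-1)]$. The number of late vertices is binomial with mean of order $\log N$. Given that $x$ is late, the walk from $x$ is still at $x$ at time $t_n(-1)$, and the configuration at that time has law $\nu(\,\cdot\mid x\text{ isolated})$. This law has bounded density with respect to $\nu$.

By Lemma~\ref{l:hom}, the quenched law of the displacement during the next $vn^2$ units of time, divided by $n$, therefore converges weakly in probability to the heat kernel at time $v$. Total variation distance is lower semicontinuous under weak convergence. So, with conditional probability $1-o(1)$, the walk from $x$ is at distance at least $\Psi(v)-\eps$ from $\pi$ at time $t_n(-1)+vn^2$. The expected number of late vertices for which this fails is $o(\log N)$, and hence whp it holds for some late vertex. Since $t_n(0)+un^2\leq t_n(-1)+vn^2$, we get $\D(t_n(0)+un^2)\geq\Psi(v)-\eps$ whp. Let $v\downarrow\max\{u,0\}$ and $\eps\downarrow0$.
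\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:time}]
By passing to subsequences, we may assume that $\mu n^2/\log\log n$ either tends to infinity or is bounded. In the first case, Theorem~\ref{t:profile}(2) gives
\[
\tmix(\eps)=t_n(0)+(\Psi^{-1}(\eps)+o_\PP(1))n^2.
\]
In the second case, $w_n=O(\mu^{-1}\log\log n)=o(t_n(0))$. Lemma~\ref{l:low} gives $\tmix(\eps)\geq t_n(-1)$ whp. Inequality \eqref{e:master} with $j$ large, together with Proposition~\ref{p:bdd}(1), gives $\tmix(\eps)\leq t_n(0)+O_\PP(w_n)$. The formula follows in both cases. The cut-off criterion follows from it, because $\Psi^{-1}$ is strictly decreasing.
\end{proof}

\appendix

\section{Static estimates}\label{a:static}

\begin{proof}[Proof of Lemma~\ref{l:finite}]
We recall the argument of \cite{CCN}, in order to check that it allows unequal parameters. For $d=2$, a finite cluster of diameter at least $L$ is surrounded by a dual circuit of diameter at least $L$ that crosses only closed edges. This event is decreasing, and its probability is exponentially small at density $p'>\frac12$ \cite{Gri}.

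For $d\geq3$, by \cite{GM} there is a $K$ such that, at density $p'$, the origin percolates in $\{0,\dots,K\}\times\Z^{d-1}$ with some probability $\theta_K>0$. A cluster of diameter at least $L$ enters at least $L/(2K+2)-1$ consecutive disjoint slabs of this width in one of the $2d$ directions. Explore the cluster slab by slab. When it first reaches a slab, the edges of that slab are unexplored, and they connect the entry point to infinity with probability at least $\theta_K$. The bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:reg}]
The expected number of refreshes up to time $n^3/\mu$ is $dn^{d+3}$, and the configuration just after a refresh has law $\nu$. So it suffices to show that each of \eqref{R1}--\eqref{R3} fails with $\nu$-probability $o(n^{-K})$ for every $K$. We call such probabilities negligible.

\medskip\noindent\textbf{1. Properties \eqref{R1} and \eqref{R2}.}
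The variables $\one_{\{y\in G\}}$ and $\piv(y)$ depend only on the edges in $B(y,\ell)$, and are at most $C\ell^d$. The first has mean at least $\theta$. Closing an edge counted by $\piv(y)$ leaves $y$ outside $G$, in a cluster that touches this edge. Writing $\mathcal C(y)$ for the cluster of $y$, we get from Lemma~\ref{l:finite} that
\[
\nu(\piv(y))\leq\frac{2dp}{1-p}\,\nu\big(|\mathcal C(y)|\one_{\{y\notin G\}}\big)\leq C.
\]
Split $B(z,\ell^4)$ into $(2\ell+1)^d$ classes of vertices at mutual distances greater than $2\ell$, and apply Hoeffding's inequality in each class. This gives \eqref{R2}, and \eqref{R1} for $r=\ell^4$, except with probability $\ee^{-c\ell^d}$. Larger radii follow by packing.

\medskip\noindent\textbf{2. Property \eqref{R3}.}
We use Barlow's heat kernel bounds \cite[Theorem~1 and the remarks after it]{Bar}. Let $q_t$ be the transition density, with respect to the degree measure, of the constant-speed walk on the infinite cluster $\mathcal C_\infty\subset\Z^d$. There are an exponent $\eps_d>0$ and random variables $S_x$ with $\PP(x\in\mathcal C_\infty,S_x\geq k)\leq C\ee^{-ck^{\eps_d}}$ such that, for $x,y\in\mathcal C_\infty$ and $t\geq\max\{1,S_x,|x-y|_1\}$,
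\begin{equation}\label{e:barlow}
ct^{-d/2}\ee^{-C|x-y|_1^2/t}\leq q_t(x,y)\leq Ct^{-d/2}\ee^{-c|x-y|_1^2/t}.
\end{equation}
Choose $b>1/\eps_d$. Identify $B=B(z,n/3)$ with a box in $\Z^d$, and complete the configuration outside it independently. Except with negligible probability, every $x\in G\cap B(z,n/8)$ lies in $\mathcal C_\infty$ and has $S_x\leq\ell$.

Let $x,y$ be two such vertices with $|x-y|\leq r$. By \eqref{e:barlow}, $q_{r^2}(x,y)\geq cr^{-d}$. For $w\in\mathcal C_\infty$ on the boundary of $B$ we have $\sup_\sigma q_\sigma(y,w)\leq Cn^{-d}$. Indeed, this follows from \eqref{e:barlow} when $\sigma\geq|y-w|_1$, and from the Carne--Varopoulos bound otherwise. So paths that touch the boundary of $B$ contribute at most $Cn^{-d}$ to $q_{r^2}(x,y)$. Let $q^B$ be the transition density of the walk whose jumps out of $B$ are suppressed. For a small constant $c_0$ and $\ell\leq r\leq c_0n$, we conclude that $q^B_{r^2}(x,y)\geq cr^{-d}$. On the other hand, the spectral theorem gives
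\[
\sum_{x,y}q^B_{t}(x,y)(g(x)-g(y))^2\leq Ct\,\cE_\eta(g).
\]
Taking $t=r^2$ and summing over boundedly many centres $z$ proves \eqref{R3} for $r\leq c_0n$.

For larger $r$, cover $\T$ by boundedly many overlapping balls of radius $c_0n/4$. By \eqref{R1}, each contains at least $cN$ vertices of $G$. The case $r=c_0n$ bounds the variance of $g$ on $G$ within each ball, and also the squared difference of its means on overlapping balls, by $Cn^{2-d}\cE_\eta(g)$. Chaining gives \eqref{R3} for $r\in[c_0n,n]$.
\end{proof}

\section{Identification of the diffusivity}\label{a:hom}

In this appendix we prove Lemma~\ref{l:hom}. Fix $q\neq0$, put $k=2\pi q/n$, and write $\kappa$ for the Euclidean norm of $k$. Then $\kappa\asymp1/n$ and $a\kappa^2n^2=\Lambda_q$. For a complex function $\psi$ of the configuration on $\T$, let
\[
\cW(\psi)=\frac1{2d}\sum_{i=1}^d\nu\Big(\eta(0,e_i)\,\big|\ee^{\ii k_i}\psi(\vartheta_{e_i}\eta)-\psi(\eta)\big|^2\Big).
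\]
This is the mean energy per vertex of the function $x\mapsto\chi_q(x)\psi(\vartheta_x\eta)$. On functions of this form, the generator of the walk and the environment acts as $-\mathcal A$, where $\mathcal A$ is the self-adjoint operator on $L^2(\nu)$ with form $\cW+\mu\cV$.

\medskip\noindent\textbf{1. A lower bound on $\cW$.}
Write $\psi=\bar\psi+\psi^0$ with $\bar\psi=\nu(\psi)$, and let $\|\cdot\|_\nu$ be the norm of $L^2(\nu)$. We claim that
\begin{equation}\label{e:Wlow}
\cW(\psi)^{1/2}\geq\sqrt a\,\kappa|\bar\psi|-\frac Cn\Big(\|\psi^0\|_\nu+\frac{|\bar\psi|}n\Big).
\end{equation}
Up to an error of the size allowed in \eqref{e:Wlow}, the difference in the definition of $\cW$ equals $\ii k_i\bar\psi+\psi^0\circ\vartheta_{e_i}-\psi^0$. We transfer $\psi^0$ to $\Z^d$. For a configuration $\omega$ on $\Z^d$, let $\omega^z$ be the configuration on $\T$ obtained by periodising the edges $(y,y+e_i)$ with $y\in z+[-n/2,n/2)^d$. It has law $\nu$. Let $w$ be the uniform law on $\{z\colon|z|\leq n/4\}$, and put $\phi(\omega)=\sum_zw(z)\psi^0(\omega^z)$. Then
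\[
\phi(\vartheta_{e_i}\omega)-\phi(\omega)=\sum_zw(z)\big[\psi^0(\vartheta_{e_i}\omega^z)-\psi^0(\omega^z)\big]+\sum_z\big[w(z-e_i)-w(z)\big]\psi^0(\vartheta_{e_i}\omega^z).
\]
The last sum has $L^2$-norm at most $C\|\psi^0\|_\nu/n$. Moreover, $\omega^z(0,e_i)=\omega(0,e_i)$ whenever $w(z)>0$. By Minkowski's inequality, $\cW(\psi)^{1/2}$ is therefore, up to the allowed error, at least
\[
\Big(\frac1{2d}\sum_{i=1}^d\EE\Big[\omega(0,e_i)\big|\ii k_i\bar\psi+\phi(\vartheta_{e_i}\omega)-\phi(\omega)\big|^2\Big]\Big)^{1/2}.
\]
By \eqref{e:a} with $\zeta=k/\kappa$, this is at least $\sqrt a\,\kappa|\bar\psi|$.

\medskip\noindent\textbf{2. The ground state.}
Let $\lambda_1$ be the lowest eigenvalue of $\mathcal A$. Test the form with $\psi=1+\ii\kappa\phi$, where $\phi$ is a fixed near-minimiser in \eqref{e:a} for $\zeta=k/\kappa$. Since $\mu\to0$, the term $\mu\cV(\psi)$ is $o(\kappa^2)$, and we get $\lambda_1\leq(a+o(1))\kappa^2$. By \eqref{e:lsi}, a normalised ground state has variance at most $\lambda_1/\mu=o(1)$, because $\mu n^2\to\infty$. After multiplication by a phase, it is thus within $o(1)$ of the constant $1$. Now \eqref{e:Wlow} gives $\lambda_1=(a+o(1))\kappa^2$. Consequently, uniformly in $t\leq un^2$,
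\begin{equation}\label{e:ann}
\big\|\ee^{-t\mathcal A}1-\ee^{-a\kappa^2t}\big\|_\nu\to0.
\end{equation}

\medskip\noindent\textbf{3. From annealed to quenched.}
Put $\psi_t=(Q_{0,t}\chi_q)(0)$. By translation covariance, $(Q_{0,t}\chi_q)(x)$ is $\chi_q(x)$ times $\psi_t$ evaluated in the environment shifted by $x$. By reversibility of the environment, $\EE[\psi_t\mid\eta_t]=(\ee^{-t\mathcal A}1)(\eta_t)$. Using \eqref{e:diss}, then Jensen's inequality, and then \eqref{e:Wlow} and \eqref{e:ann}, we obtain
\[
\frac{\dd}{\dd t}\EE|\psi_t|^2\leq-2\,\cW\big(\ee^{-t\mathcal A}1\big)\leq-2\kappa^2\big(a\,\ee^{-2a\kappa^2t}-o(1)\big).
\]
Integration gives $\EE|\psi_{un^2}|^2\leq\ee^{-2\Lambda_qu}+o(1)$, while $\EE[\psi_{un^2}]\to\ee^{-\Lambda_qu}$ by \eqref{e:ann}. Hence $\psi_{un^2}\to\ee^{-\Lambda_qu}$ in $L^2$. By translation invariance, this is the first assertion of Lemma~\ref{l:hom}. The second follows because, by time reversal, $E_{\one_0}^\eta[\chi_q(X_t)]$ has the same law as $\psi_t$.\qed

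\end{document}
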